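\documentclass[leqno, 10pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cl}{\op{Cl}}
\newcommand{\Vol}{\op{Vol}}
\newcommand{\curl}{\op{curl}}
\newcommand{\dv}{\op{div}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\TT}{\mathrm{TT}}
\newcommand{\lm}{\lambda_{\min}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral asymmetry and the spinorial Yamabe problem]{SPECTRAL ASYMMETRY, CONFORMAL CLASSES,\\ AND THE SPINORIAL YAMABE PROBLEM}
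\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two conformal invariants obtained by minimizing the size of the first positive, and of the first negative, Dirac eigenvalue over the unit volume metrics of a conformal class. Neither exceeds its value on the round sphere. The spinorial Yamabe problem asks whether, as for the Einstein-Hilbert action, the inequality is strict for every other conformal class. We show that the answer is negative in every dimension $n\geq 3$: there are non-round conformal classes on $S^n$ for which both invariants take the round value and neither is attained. For $n\geq 6$ such classes fill an open set. In dimension three we obtain an open set of classes, containing the nearly round Berger spheres, on which the inequality is strict for one half of the spectrum and is an equality for the other.
\end{abstract}

\maketitle

\section{Introduction}

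This paper is about the positive and negative halves of the Dirac spectrum and their behavior over a conformal class. Let $(M^n,g)$, $n\geq3$, be a closed connected spin manifold with Dirac operator $D_g$. Atiyah-Patodi-Singer~\cite{APS} compared the two halves by means of the eta function. Ponge~\cite{Po} compared the zeta functions attached to cuts in the upper and lower halfplanes, and showed that in even dimension their difference recovers the volume at $s=n$ and the Einstein-Hilbert action at $s=n-2$. Those formulas are local and depend only on the large eigenvalues.

The smallest eigenvalues are tied to the same two functionals in a global way. Let $Y(M,[g])$ be the infimum of the Einstein-Hilbert action over the unit volume metrics conformal to $g$. By the theorem of Aubin~\cite{Au} and Schoen~\cite{Sc} we have $Y(M,[g])<Y(S^n)$ unless $M$ is conformally the round sphere, and this is why the infimum is always attained. The spectral counterparts of $Y(M,[g])$, which go back to Lott~\cite{Lo} and Ammann~\cite{Am1}, are
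\begin{equation}\label{eq:def}
 \lm^{\pm}(M,[g])=\inf_{\tilde g\in[g]}|\lambda_1^{\pm}(\tilde g)|\Vol(M,\tilde g)^{1/n},
\end{equation}
where $\lambda_1^+$ and $\lambda_1^-$ are the first positive and the first negative eigenvalue. Hijazi~\cite{Hij} bounded their squares from below by $\frac{n}{4(n-1)}Y(M,[g])$, with equality on the round sphere. Ammann~\cite{Am1} (see also~\cite{AGHM}) proved that
\begin{equation}\label{eq:aubin}
 \lm^{\pm}(M,[g])\leq \sigma_n:=\frac n2\Vol(S^n)^{1/n},
\end{equation}
and in~\cite{Am2} he showed that a (possibly degenerate) minimizing metric exists when the inequality is strict. The basic question since then has been whether the analogue of the Aubin-Schoen theorem holds, that is, whether~(\ref{eq:aubin}) is strict for every conformal class other than the round one.

Several results point to a positive answer. For conformally flat manifolds with invertible Dirac operator, Ammann-Humbert-Morel~\cite{AHM} obtained strict inequality when the mass endomorphism, i.e., the constant term of the Green kernel, has an eigenvalue of the right sign. For generic metrics that are flat near a point this endomorphism is nonzero~\cite{ADHH}. When $n\equiv 3 \bmod 4$ the spectrum need not be symmetric, and the method then gives only one of the two inequalities. Perturbations of the round sphere were studied by Isobe~\cite{Is} and Isobe-Sire-Xu~\cite{ISX}. For recent related work see~\cite{Ma}, \cite{WZ} and~\cite{WX}. To our knowledge no non-round class with equality in~(\ref{eq:aubin}) was known.

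We show that the answer is negative in all dimensions $n\geq3$. More precisely, we prove the following.\smallskip

(i) For every $n\geq3$ there are metrics $g$ on $S^n$, arbitrarily close to the round metric and not conformally diffeomorphic to it, such that
\begin{equation}\label{eq:main}
 |\lambda|\Vol(S^n,\tilde g)^{1/n}>\sigma_n\qquad\text{for all $\tilde g\in[g]$ and all $\lambda\in\op{Sp}D_{\tilde g}$}.
\end{equation}
Thus $\lm^+=\lm^-=\sigma_n$ and neither infimum is attained (Theorem~\ref{thm:A}).\smallskip

(ii) For $n\geq6$ the property~(\ref{eq:main}) holds on a nonempty open set of conformal classes. Hence strict inequality is not even generic (Theorem~\ref{thm:B}).\smallskip

(iii) For $n=3$ there is an open set of conformal classes on which $\lm^-<\lm^+=\sigma_3$, the second infimum not being attained. It contains all non-round left-invariant metrics on $SU(2)$ close to the round one (Theorem~\ref{thm:C}).\smallskip

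The third result exhibits a spectral asymmetry which affects the whole conformal class: the minimization problem is solvable on one side of the spectrum and not on the other.

These results rest on a second variation formula. If the round metric is deformed in a transverse traceless direction $a$, then the Einstein-Hilbert action decreases. By contrast, the Dirac eigenvalue issuing from a unit Killing spinor $U$ changes to second order by
\begin{equation}\label{eq:intro-Q}
 \frac14\|a\|_2^2+\langle\tau(a)U,U\rangle,
\end{equation}
where $\tau(a)$ is a $4$-vector in $\R^{n+1}$ (Proposition~\ref{prop:Q}). The first term is \emph{positive}. The second one vanishes when $a$ has enough reflection symmetries, and for $n=3$ it is the helicity of $a$. The difficulty is that~(\ref{eq:intro-Q}) must dominate the higher order terms at all M\"obius images of $U$ at once, although it tends to zero as they concentrate. In dimensions $3$ and $4$ the errors are a priori larger than $\|a\|_2^2$, and we remove their leading part by an exact cancellation (Lemma~\ref{lem:R}).

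The closest precedent is in CR geometry, where Cheng-Malchiodi-Yang~\cite{CMY} proved that the CR Sobolev quotient of nearly standard Rossi spheres is not attained. Expanding the energy in the metric around the family of round solutions is a standard idea, used for instance in~\cite{Br} and~\cite{ISX}. We also use the centering argument of Hersch~\cite{He}, and the splitting into positive and negative frequencies known from self-dual Einstein fillings~\cite{Bi}. All our examples are on spheres. We make no claim for $n=2$, and for $n=4,5$ we do not obtain an open set.

The plan is as follows. Section~\ref{sec:background} contains the background material. In Section~\ref{sec:Q} we compute the second variation, and in Section~\ref{sec:energy} we compare it with the energy of an actual solution. In Section~\ref{sec:centering} we deal with concentration. We prove (i) and (ii) in Section~\ref{sec:mirror}, and (iii) in Section~\ref{sec:three}. Two facts about tensors on $S^3$ are proved in the Appendix.

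\begin{notation}
We set $p=\frac{2n}{n-1}$ and $q=\frac{2n}{n+1}$, so that $2<p\leq3$, $\frac1p+\frac1q=1$ and $\frac1q=\frac1p+\frac1n$. The round metric is $g_0$ and $\mu$ is its volume measure, normalized to total mass~$1$. The norms $\|\cdot\|_s$, $\|\cdot\|_{1,s}$ and $\|\cdot\|_{-1,s}$ are those of $L^s$, $W^{1,s}$ and $W^{-1,s}$ with respect to $\mu$. All inner products are real, and $(\phi,\psi)=\int\langle\phi,\psi\rangle d\mu$.
\end{notation}

\section{General background}\label{sec:background}

In this section we state the known results that we need, and we estimate the Dirac operator of a metric close to the round one.

\subsection{The spinorial Yamabe equation}
We consider the equation
\begin{equation}\label{eq:Y}
 D_g\psi=\frac n2|\psi|^{p-2}\psi.
\end{equation}
By a \emph{solution} we mean a nonzero $C^1$ solution, and its \emph{energy} is
\[
 E(\psi)=\Vol(S^n)^{-1}\int|\psi|^pdv_g.
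\]
If $\psi$ is a solution for $g$, then $\Omega^{-(n-1)/2}\psi$ is a solution for $\Omega^2g$, with the same measure $|\psi|^pdv_g$.

\begin{theorem}[\cite{Hij}, \cite{Am1}, \cite{Am2}]\label{thm:ammann}
We have $\lm^+(M,[g])\leq\sigma_n$, with equality for the round sphere. If the inequality is strict, then~(\ref{eq:Y}) has a solution of energy $(\lm^+/\sigma_n)^n$.
\end{theorem}

\begin{theorem}[\cite{BMW}]\label{thm:BMW}
On the round sphere, any $H^{1/2}$ solution of~(\ref{eq:Y}) of energy $1$ is the image under a M\"obius transformation of a spinor $U$ with $|U|=1$ and $\nabla_XU=-\frac12X\cdot U$.
\end{theorem}

Assume that $D_g$ is invertible. The inverse of the Dirac operator of $\Omega^2g$ is unitarily equivalent to $\Omega^{1/2}D_g^{-1}\Omega^{1/2}$. Moreover $\|\Omega^{1/2}u\|_{L^q}^2\leq\|\Omega\|_{L^n}\|u\|_{L^2}^2$ by H\"older's inequality, with equality exactly when $|u|^2$ is proportional to $\Omega^n$. By density this gives the known formula
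\begin{equation}\label{eq:dual}
 \frac1{\lm^+(M,[g])}=\sup_{\phi\neq0}\|\phi\|_{L^q}^{-2}\int\langle D_g^{-1}\phi,\phi\rangle dv_g.
\end{equation}

\begin{lemma}\label{lem:reduction}
Suppose that $D_g$ is invertible and that~(\ref{eq:Y}) has no solution of energy $\leq1$. Then $\lm^+(M,[g])=\sigma_n$ and the infimum is not attained.
\end{lemma}
\begin{proof}
The equality follows from Theorem~\ref{thm:ammann}. Suppose that $\Omega^2g$ attains the infimum, and let $u$ be an eigenvector of $\Omega^{1/2}D_g^{-1}\Omega^{1/2}$ for its largest eigenvalue. Then~(\ref{eq:dual}) forces equality in H\"older's inequality. Hence a multiple of $\Omega^{-1/2}u$ is a solution of energy $1$, a contradiction.
\end{proof}

\subsection{Spinors on the sphere}
Let $\Cl$ be the real Clifford algebra of $\R^{n+1}$, with $v^2=-|v|^2$. Let $\Sigma$ be an irreducible complex module over its even part, with an invariant inner product. Spinors on $S^n\subset\R^{n+1}$ are $\Sigma$-valued functions (see, e.g.,~\cite{Ba}). For $X\in T_xS^n$, Clifford multiplication and the connection are given by
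\[
 X\cdot\psi=xX\psi,\qquad \nabla_X\psi=\partial_X\psi-\frac12X\cdot\psi.
\]
The Killing spinors of Theorem~\ref{thm:BMW} are thus the constant functions. Let $(e_i)$ be a local orthonormal frame, $\Gamma=\sum e_i\cdot\partial_{e_i}$, and $\Delta\geq0$ the Laplacian on functions. The round Dirac operator and its Lichnerowicz formula read
\begin{equation}\label{eq:Gamma}
 D_0=\Gamma+\frac n2,\qquad \Gamma(\Gamma+n-1)=\Delta.
\end{equation}

For even $n$ the spectrum is symmetric. For odd $n$ there are two choices of $\Sigma$, and they give opposite Dirac operators. It is therefore enough to study $\lm^+$, provided that we allow both choices.

\subsection{Perturbations of the round Dirac operator}
Let $\cA$ be the space of smooth symmetric tracefree endomorphisms of $TS^n$, with the $C^\infty$ topology. For $a\in\cA$ put $g_a=g_0(e^a\cdot,e^a\cdot)$. This metric has the same volume form as $g_0$, and $a\mapsto[g_a]$ identifies $\cA$ with the space of conformal classes.

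Let $\cL X\in\cA$ be the symmetric tracefree part of $\nabla X$. Every $a\in\cA$ has an $L^2$-orthogonal decomposition $a=a^{\TT}+\cL X$ with $X$ smooth and $\dv a^{\TT}=0$. We call $a^{\TT}$ the transverse traceless part of $a$.

Put $b=e^{-a}$, and identify the spinors of $g_a$ and $g_0$ by means of the frames $(be_i)$ and $(e_i)$, as in~\cite{BG}. The Dirac operator of $g_a$ becomes
\begin{gather}
 D_a=\sum_ie_i\cdot\nabla_{be_i}+\frac12(\dv b)\cdot{}+T_a,\label{eq:Da}\\
 T_a=\frac14\sum_{i,j,k\ \mathrm{distinct}}\langle b^{-1}(\nabla_{be_i}b)e_j,e_k\rangle\, e_i\cdot e_j\cdot e_k,\nonumber
\end{gather}
where $\dv b=\sum(\nabla_{e_i}b)e_i$. Indeed, the zeroth order part is the sum of a vector and a $3$-vector. The former is determined by selfadjointness and the latter by the Koszul formula. Since $\nabla_Xa$ is symmetric, $T_a$ has no term linear in $a$, and its quadratic term is
\begin{equation}\label{eq:T2}
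 T_a^{(2)}=-\frac14\sum_{i,j,k\ \mathrm{distinct}}\langle a(\nabla_{e_i}a)e_j,e_k\rangle\, e_i\cdot e_j\cdot e_k.
\end{equation}

Let $B=D_a-D_0$, and let $B_1$ and $B_2$ be its terms of degree one and two in $a$. These operators are symmetric. For $|a|\leq1$ we have $|T_a|\leq C|a||\nabla a|$ and
\begin{equation}\label{eq:pointwise}
 \Big|\Big(B-\sum_{1\leq i\leq m}B_i\Big)\psi\Big|\leq C|a|^m\big(|a||\nabla\psi|+|\nabla a||\psi|\big),\qquad m=0,1,2.
\end{equation}
The operators $B_1$ and $B_2$ obey the bounds with $m=0$ and $m=1$ respectively. We measure the size of $a$ by
\[
 \delta=\delta(a)=\|a\|_\infty+\|\nabla a\|_n.
\]

\begin{lemma}\label{lem:B}
Let $s\in\{2,p\}$, with conjugate exponent $s'$, and let $\delta$ be small enough.

1) $B$ has norm $O(\delta)$ from $W^{1,s'}$ to $L^{s'}$ and from $L^s$ to $W^{-1,s}$.

2) $D_a$ is invertible between these spaces, and its inverse $G_a$ differs from $G_0$ by $O(\delta)$ in norm.

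3) For $\phi$ in a bounded subset of $C^1$ we have
\[
 \|B\phi\|_{-1,s}+\|B_1\phi\|_{-1,s}\leq C\|a\|_s,\qquad \|(B-B_1)\phi\|_{-1,s}\leq C\delta\|a\|_s.
\]
\end{lemma}
\begin{proof}
As $1<s'<n$, the first bound in 1) follows from~(\ref{eq:pointwise}) and the H\"older and Sobolev inequalities. The second one follows by duality. Part 2) then follows from the invertibility of $D_0$.

For 3), let $c$ be $b-1$, $-a$ or $b-1+a$. Then for any test spinor $\theta$,
\[
 \Big(\sum e_i\cdot\nabla_{ce_i}\phi+\frac12(\dv c)\cdot\phi,\theta\Big)=\frac12\sum\big[(e_i\cdot\nabla_{ce_i}\phi,\theta)+(\phi,e_i\cdot\nabla_{ce_i}\theta)\big].
\]
This is bounded by $C\|c\|_s\|\theta\|_{1,s'}$. In addition, $|(T_a\phi,\theta)|\leq C\|a\|_s\|\nabla a\|_n\|\theta\|_{1,s'}$.
\end{proof}

In particular $G_a-G_0$ has norm $O(\delta)$ from $L^q$ to $L^p$. With our normalization of $\mu$, formula~(\ref{eq:dual}) and Theorem~\ref{thm:ammann} give
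\begin{equation}\label{eq:sharp}
 \frac{\sigma_n}{\lm^+(S^n,[g_a])}=\frac n2\sup_{\phi\neq0}\frac{(G_a\phi,\phi)}{\|\phi\|_q^2},\qquad \frac n2(G_0\phi,\phi)\leq\|\phi\|_q^2.
\end{equation}

\section{The second variation at a Killing spinor}\label{sec:Q}

Throughout this section $U\in\Sigma$ is a unit vector, seen as a solution of~(\ref{eq:Y}) on the round sphere. The linearization of the equation at $U$ is
\[
 J_U=D_0-P_U,\qquad P_Uw=\frac n2w+\frac n{n-1}\langle w,U\rangle U.
\]
Writing $\bar w=\int w\,d\mu$, we set
\[
 \ell_U(w)=\Big(\bar w-\langle\bar w,U\rangle U,\ \int\langle w,U\rangle x\,d\mu\Big)\in U^\perp\oplus\R^{n+1}.
\]
The following nondegeneracy property is essentially due to Isobe~\cite{Is}.

\begin{lemma}\label{lem:J}
The map $\ell_U$ is a bijection from $\ker J_U$ onto $U^\perp\oplus\R^{n+1}$. For $s\in\{2,p\}$ we have, uniformly in $U$,
\begin{equation}\label{eq:fredholm}
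 \|w\|_s\leq C\big(\|J_Uw\|_{-1,s}+|\ell_U(w)|\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $J_Uw=0$ and put $f=\langle w,U\rangle$, so that $\Gamma w=\frac n{n-1}fU$. Applying $\Gamma+n-1$ gives $\Delta w=nfU+\frac n{n-1}df\cdot U$. Pairing with $U$ we get $\Delta f=nf$, so $f$ is a linear function. If $f=0$, then $w$ is a constant orthogonal to $U$.

Conversely, these constants lie in $\ker J_U$. By~(\ref{eq:Gamma}), so does $fU+\frac1{n-1}df\cdot U$ for every linear $f$. This proves the first claim. The estimate follows because $J_U$ is Fredholm from $L^s$ to $W^{-1,s}$ and $U$ ranges over a compact set.
\end{proof}

Since $\nabla_XU=-\frac12X\cdot U$ and $a$ is symmetric and tracefree, formula~(\ref{eq:Da}) gives
\begin{equation}\label{eq:B1B2}
 B_1U=-\frac12(\dv a)\cdot U,\qquad (B_2U,U)=\frac14\|a\|_2^2+\langle\tau(a)U,U\rangle,
\end{equation}
where $\tau(a)=\int T_a^{(2)}d\mu\in\Cl$. For distinct indices $e_i\cdot e_j\cdot e_k$ acts as $xe_ie_je_k$. Hence $\tau(a)$ lies in $\Lambda^4\R^{n+1}$, and the map $\tau$ is $O(n+1)$-equivariant.

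\begin{proposition}\label{prop:Q}
For every $a\in\cA$ there is a unique $v$ with $J_Uv=-B_1U$ and $\ell_U(v)=0$. The quadratic form $Q_U(a):=(B_2U,U)+(B_1U,v)$ satisfies
\begin{equation}\label{eq:Q}
 Q_U(a)=\frac14\|a^{\TT}\|_2^2+\langle\tau(a^{\TT})U,U\rangle,\qquad |Q_U(a)|\leq C\|a\|_{1,q}^2.
\end{equation}
\end{proposition}
\begin{proof}
Consider the functional $I(a,\psi)=\frac12(D_a\psi,\psi)-\frac n{2p}\|\psi\|_p^p$. Since $U$ is a solution and $(B_1U,U)=0$, the pair $(0,U)$ is critical with respect to both variables. The Hessian there is
\[
 H(a,v)=(B_2U,U)+2(B_1U,v)+(J_Uv,v).
\]
The flow of a vector field $X$ acts on pairs $(a,\psi)$: we pull back $g_a$ and $\psi$, and then rescale conformally to restore the volume form. This action preserves $I$, so the orbit of $(0,U)$ consists of critical points. Its tangent vector has the form $(\cL X,v_X)$, and therefore lies in the null space of $H$.

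Now write $a=a^{\TT}+\cL X$. By~(\ref{eq:B1B2}) the part $a^{\TT}$ does not contribute to $B_1U$. Hence $J_Uv_X=-B_1U$ and $H(a,v_X)=H(a^{\TT},0)$. By Lemma~\ref{lem:J} we obtain $v$ by adding to $v_X$ a unique element of $\ker J_U$, and this does not change $H$. As $H(a,v)=Q_U(a)$, the formula follows from~(\ref{eq:B1B2}).

Finally, $\|v\|_p\leq C\|a\|_p\leq C\|a\|_{1,q}$ by~(\ref{eq:fredholm}). Also $\|B_1U\|_q\leq C\|a\|_{1,q}$ and $|(B_2U,U)|\leq C\|a\|_p\|a\|_{1,q}$. This gives the bound.
\end{proof}

We say that $a\in\cA$ is \emph{mirror symmetric} if there are orthonormal vectors $u_1,\dots,u_{n-2}$ in $\R^{n+1}$ such that $a$ is invariant under the reflections in the hyperplanes $u_i^\perp$.

\begin{corollary}\label{cor:mirror}
If $a$ is mirror symmetric, then $Q_U(a)=\frac14\|a^{\TT}\|_2^2$.
\end{corollary}
\begin{proof}
The $4$-vector $\tau(a^{\TT})$ is invariant under the reflections. It thus belongs to the fourth exterior power of the $3$-dimensional space orthogonal to the $u_i$, and so it vanishes.
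\end{proof}

\section{The energy of a centered solution}\label{sec:energy}

A solution $\psi$ for $g_a$ is called \emph{centered} if $\int x|\psi|^pd\mu=0$. In this section we consider a sequence $a_j\in\cA$ with $\delta(a_j)\to0$, together with centered solutions $\psi_j$ for $g_{a_j}$ such that $E(\psi_j)\leq1$. We begin with a concentration-compactness argument of the usual kind.

\begin{lemma}\label{lem:compact}
A subsequence of $(\psi_j)$ converges in $L^p$ to a unit vector of $\Sigma$.
\end{lemma}
\begin{proof}
Put $\phi_j=|\psi_j|^{p-2}\psi_j$ and $E_j=E(\psi_j)=\|\phi_j\|_q^q$. Then $\psi_j=\frac n2G_{a_j}\phi_j$, so by~(\ref{eq:sharp}),
\[
 E_j=\frac n2(G_{a_j}\phi_j,\phi_j)\leq(1+o(1))E_j^{2/q}.
\]
As $q<2$, it follows that $E_j\to1$ and $\frac n2(G_0\phi_j,\phi_j)\to1$.

The sequence $(\psi_j)$ is bounded in $W^{1,q}$. We may thus assume that $\phi_j\to\phi$ almost everywhere and weakly in $L^q$. Let $m=\|\phi\|_q^q$. By the Brezis-Lieb lemma~\cite{BL} we have $\|\phi_j-\phi\|_q^q\to1-m$. Applying~(\ref{eq:sharp}) to $\phi$ and to $\phi_j-\phi$ gives $1\leq m^{2/q}+(1-m)^{2/q}$. Hence $m$ is $0$ or $1$.

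Suppose that $m=0$. We may assume that $|\phi_j|^q\mu$ converges weakly to a probability measure $\nu$. Its center of mass is $0$, so it is not a point mass. Choose smooth functions $\chi_1,\chi_2\geq0$ with $\chi_1^2+\chi_2^2=1$ which are not constant on the support of $\nu$. The commutators $[G_0,\chi_i]$ have order $-2$, so they are compact from $L^q$ to $L^p$. Using~(\ref{eq:sharp}) and the strict Jensen inequality, we get
\[
 1=\lim_j\frac n2\sum_i(G_0\chi_i\phi_j,\chi_i\phi_j)\leq\sum_i\Big(\int\chi_i^qd\nu\Big)^{2/q}<\sum_i\int\chi_i^2d\nu=1,
\]
which is absurd.

Thus $m=1$ and $\phi_j\to\phi$ in $L^q$. Consequently $\psi_j$ converges in $L^p$ to a centered $W^{1,q}$ solution of energy $1$ on the round sphere. The only M\"obius transformations that send $\mu$ to a centered measure are the isometries. By Theorem~\ref{thm:BMW} the limit is therefore a unit constant.
\end{proof}

Let us introduce the symmetric operators
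\[
 K_a=B-BG_aB,\qquad K_a^{(2)}=B_1+B_2-B_1G_0B_1,
\]
and the remainder $R_U(a)=((K_a-K_a^{(2)})U,U)$.

\begin{proposition}\label{prop:energy}
Along a subsequence there are unit vectors $U_j\in\Sigma$ such that
\[
 \frac12(E(\psi_j)-1)=Q_{U_j}(a_j)+R_{U_j}(a_j)+o(\|a_j\|_2^2).
\]
\end{proposition}
\begin{proof}
We use the subsequence of Lemma~\ref{lem:compact} and drop the index $j$. Let $U=\bar\psi/|\bar\psi|$ and $w=\psi-U$. Then $\|w\|_p\to0$ and the first component of $\ell_U(w)$ is zero. Define $\cN$ by
\[
 \frac n2(|\psi|^{p-2}\psi-U)=P_Uw+\cN.
\]
Since $2<p\leq3$ we have $|\cN|\leq C|w|^{p-1}$, and the equation becomes
\begin{equation}\label{eq:w}
 J_Uw=-BU-Bw+\cN.
\end{equation}
For $s\in\{2,p\}$ and $\frac1t=\frac1s+\frac1n$ we have $L^t\subset W^{-1,s}$. As $(p-2)n=p$, H\"older's inequality gives
\begin{equation}\label{eq:N}
 \|\cN\|_{-1,s}\leq C\|w\|_s\|w\|_p^{p-2}=o(\|w\|_s).
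\end{equation}
Expanding the centering condition gives $|\ell_U(w)|\leq C(\|w\|_2^2+\|w\|_p^p)$.

We first apply~(\ref{eq:fredholm}) with $s=p$. By~(\ref{eq:w}), (\ref{eq:N}) and Lemma~\ref{lem:B} we obtain $\|w\|_p\leq C\|a\|_p$. Therefore
\begin{equation}\label{eq:wp}
 \|w\|_p^p\leq C\|a\|_p^p\leq C\delta^{p-2}\|a\|_2^2=o(\|a\|_2^2).
\end{equation}
We next apply~(\ref{eq:fredholm}) with $s=2$, which now yields $\|w\|_2\leq C\|a\|_2$. Finally we apply it to $w-v$, with $v$ as in Proposition~\ref{prop:Q}. Since $J_U(w-v)=-(B-B_1)U-Bw+\cN$, we obtain
\[
 \|w-v\|_2=o(\|a\|_2).
\]
Put $w_1=-G_aBU$ and $v_1=-G_0B_1U$. Lemma~\ref{lem:B} shows that
\[
 \|w_1\|_p\leq C\|a\|_p,\qquad \|v_1\|_2\leq C\|a\|_2,\qquad \|w_1-v_1\|_2\leq C\delta\|a\|_2.
\]

We now compute $(BU,\psi)$ in two ways. First, we have the pointwise estimate
\[
 \Big|\langle U,|\psi|^{p-2}\psi-\psi\rangle-\frac1n(|\psi|^p-1)\Big|\leq C|w|^p.
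\]
For large $w$ this is clear. For small $w$ both terms are equal to
\[
 \frac1{n-1}\big(2\langle w,U\rangle+|w|^2\big)+\frac2{(n-1)^2}\langle w,U\rangle^2+O(|w|^3).
\]
Since $(BU,\psi)=(U,D_a\psi)-\frac n2(U,\psi)$, it follows from this and~(\ref{eq:wp}) that
\begin{equation}\label{eq:first}
 (BU,\psi)=\frac12(E(\psi)-1)+o(\|a\|_2^2).
\end{equation}

Second, $\frac n2G_aU=U+w_1$, and so $\psi=U+w_1+G_a(P_Uw+\cN)$. Hence
\[
 (BU,\psi)=(K_aU,U)-(w_1,P_Uw)-(w_1,\cN).
\]
The last term is $O(\|a\|_p^p)$. By the estimates above we thus have
\begin{equation}\label{eq:second}
 (BU,\psi)=(K_aU,U)-(v_1,P_Uv)+o(\|a\|_2^2).
\end{equation}
Similarly $v=v_1+G_0P_Uv$, which gives $Q_U(a)=(K_a^{(2)}U,U)-(v_1,P_Uv)$. Combining this with~(\ref{eq:first}) and~(\ref{eq:second}) completes the proof.
\end{proof}

It remains to estimate $R_U(a)$. For $z\in S^n$ we put
\[
 r=|x-z|,\qquad \|a\|_*=\|a\|_2+\|r\nabla a\|_2.
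\]

\begin{lemma}\label{lem:R}
Let $\delta=\delta(a)$ be small enough.

1) We have $|R_U(a)|\leq C\delta\|a\|_{1,q}^2$.

2) If $a$ is mirror symmetric, then $|R_U(a)|\leq C\delta\|a\|_*^2$ for every $z\in S^n$.
\end{lemma}
\begin{proof}
Put $K'=K_a-K_a^{(2)}$. For smooth spinors $\phi$ and $\phi'$ we have
\begin{multline}\label{eq:Kprime}
 (K'\phi',\phi)=((B-B_1-B_2)\phi',\phi)-((B-B_1)\phi',G_aB\phi)\\
 -(B_1\phi',(G_a-G_0)B\phi)-(B_1\phi',G_0(B-B_1)\phi).
\end{multline}
Take $\phi=\phi'=U$. By~(\ref{eq:pointwise}) the first term is $O(\delta\|a\|_p\|a\|_{1,q})$. In the other three we estimate the left factor in $L^q$ by~(\ref{eq:pointwise}), and the right factor in $L^p$ by Lemma~\ref{lem:B}. This proves 1).

For 2), observe that~(\ref{eq:Da}) and Lemma~\ref{lem:B} remain valid for functions with values in $\Cl$ itself. As a real module over the even subalgebra, $\Sigma$ embeds isometrically in a direct sum of copies of $\Cl$. We may therefore work with $\Cl$-valued functions and with $U\in\Cl$.

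The operator $K'$ is symmetric, preserves parity and commutes with right multiplications. Hence $\int K'U\,d\mu=\kappa U$ for all $U\in\Cl$, where $\kappa$ is an even element acting symmetrically. This means that $\kappa$ is a combination of monomials whose degrees are divisible by $4$.

Let $s_u$ be the reflection in $u^\perp$, where $u$ is one of the vectors $u_i$. The map $\psi\mapsto u\,(\psi\circ s_u)$ intertwines the Clifford multiplications and the connections, so it commutes with $K'$. On constants it is left multiplication by $u$. Thus $\kappa$ commutes with $u_1,\dots,u_{n-2}$. In an orthonormal basis that contains these vectors, the monomials of $\kappa$ can therefore involve only the three remaining vectors. It follows that $\kappa$ is a scalar.

Next, left multiplication by the function $x$ is orthogonal and parallel, and it anticommutes with Clifford multiplication. It thus anticommutes with $D_a$ for all $a$, and hence with $K'$. Put $V(x)=-xzU$. Then
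\[
 (K'V,V)=-(K'zU,zU)=-\kappa=-(K'U,U),
\]
and consequently
\[
 2R_U(a)=(K'(U-V),U+V).
\]
The point of this identity is that $U-V=(x-z)zU$ has length $r$ and bounded derivative. We apply~(\ref{eq:Kprime}) with $\phi'=U-V$ and $\phi=U+V$. By~(\ref{eq:pointwise}) the first term is $O(\delta\|a\|_2\|a\|_*)$, and we have
\[
 \|B_1\phi'\|_2\leq C\|a\|_*,\qquad \|(B-B_1)\phi'\|_2\leq C\delta\|a\|_*.
\]
By Lemma~\ref{lem:B} with $s=2$, the right factor of the second term is $O(\|a\|_2)$ in $L^2$, and those of the last two terms are $O(\delta\|a\|_2)$. This proves 2).
\end{proof}

\section{M\"obius transformations and centering}\label{sec:centering}

In this section we bring an arbitrary solution into the situation of Section~\ref{sec:energy}. The concentration of the solution is thereby turned into a concentration of the metric.

For $y\in S^n$ and $0<\rho\leq1$, let $\Phi=\Phi_{y,\rho}$ be the dilation by $\rho$ in the stereographic coordinates centered at $y$. Put $d=|x-y|$ and $r=|x+y|$, so that $r^2+d^2=4$. From now on $\|\cdot\|_*$ refers to the point $z=-y$. With uniform constants we have
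\begin{equation}\label{eq:mobius}
 |\Phi(x)-y|=\frac{2\rho d}{\sqrt{r^2+\rho^2d^2}}\leq\frac{C\rho}{r+\rho},\qquad |d\Phi|=\frac{4\rho}{r^2+\rho^2d^2}\asymp\frac\rho{(r+\rho)^2}.
\end{equation}
Moreover $|\nabla\log|d\Phi||\leq C(r+\rho)^{-1}$ and $|d\Phi^{-1}|\asymp\rho(d+\rho)^{-2}$.

We pull back elements of $\cA$ as endomorphisms. This preserves the pointwise norm, and we have $[\Phi^*g_k]=[g_{\Phi^*k}]$ and $\Phi^*\cL X=\cL\Phi^*X$. In particular $(\Phi^*h)^{\TT}=\Phi^*(h+\cL X)$ for some smooth vector field $X$, and
\begin{equation}\label{eq:TTnorm}
 \|(\Phi^*h)^{\TT}\|_s^s\asymp\int|h+\cL X|^s\frac{\rho^n}{(d+\rho)^{2n}}\,d\mu.
\end{equation}

Let us set
\[
 \|a\|_{y,\rho}=\sup\rho^{-2}(r+\rho)^2\big(|a|+(r+\rho)|\nabla a|\big),\qquad
 \omega(\rho)=\begin{cases}\rho^3,&n=3,\\ \rho^4\log(2/\rho),&n=4,\\ \rho^4,&n\geq5.\end{cases}
\]
We also set $\tilde\omega(\rho)=\rho^2$ for $n=3$, and $\tilde\omega(\rho)=\rho^4$ for $n\geq6$.

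\begin{lemma}\label{lem:norms}
1) If $\rho\geq\frac12$, or if the $1$-jet of $k\in\cA$ vanishes at $y$, then $\|\Phi^*k\|_{y,\rho}\leq C\|k\|_{C^2}$.

2) If $\|a\|_{y,\rho}\leq1$, then $\delta(a)\leq C$ and $\|a\|_*^2\leq C\omega(\rho)$. If in addition $n=3$ or $n\geq6$, then $\|a\|_{1,q}^2\leq C\tilde\omega(\rho)$.
\end{lemma}
\begin{proof}
The case $\rho\geq\frac12$ of 1) is clear. Otherwise $|k|\leq Cd^2$ and $|\nabla k|\leq Cd$. Since $|\nabla\Phi^*k|\leq|d\Phi|\,|\nabla k|\circ\Phi+C|\nabla\log|d\Phi||\,|k|\circ\Phi$, the claim follows from~(\ref{eq:mobius}).

For 2), the quantities $\|\nabla a\|_n^n$, $\|a\|_*^2$ and $\|a\|_{1,q}^q$ are bounded by constant multiples of
\[
 \int_0^2\frac{\rho^{2n}r^{n-1}dr}{(r+\rho)^{3n}},\qquad \int_0^2\frac{\rho^4r^{n-1}dr}{(r+\rho)^4},\qquad \int_0^2\frac{\rho^{2q}r^{n-1}dr}{(r+\rho)^{3q}}.
\]
It remains to note that $3q<n$ for $n\geq6$, while $q=\frac32$ for $n=3$.
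\end{proof}

\begin{proposition}\label{prop:centering}
Let $h_j\to h$ in $\cA$ and $\ep_j\to0^+$. Suppose that each metric $g_{\ep_jh_j}$ admits a solution of energy $\leq1$. Then along a subsequence there are M\"obius transformations $\Phi_j=\Phi_{y_j,\rho_j}$, unit vectors $U_j\in\Sigma$ and elements $a_j=\ep_j(\alpha_j+\beta_j)$ of $\cA$ such that:\smallskip

(a) $\alpha_j^{\TT}=(\Phi_j^*h)^{\TT}$, $\|\alpha_j\|_{y_j,\rho_j}=O(1)$ and $\|\beta_j\|_{y_j,\rho_j}\to0$;\smallskip

(b) any element of $O(n+1)$ that fixes $y_j$ and $h_j$ also fixes $a_j$;\smallskip

(c) $Q_{U_j}(a_j)+R_{U_j}(a_j)\leq o(\ep_j^2\omega(\rho_j))$.
\end{proposition}
\begin{proof}
We first construct normal coordinates in an equivariant way. Let $h'$ belong to the compact set $\{h_j\}\cup\{h\}$. For $y\in S^n$ and small $t$, let $f_t$ be the composition of $e^{-th'(y)}$ with the exponential map of $g_{th'}$ at $y$. Fix a smooth function $\zeta$ equal to $1$ near $0$ and vanishing on $[\frac12,\infty)$. Define $F_{t,y}$ on the geodesic ball of radius $1$ about $y$ by
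\[
 F_{t,y}(f_0(\xi))=f_0\big(\xi+\zeta(|\xi|)(f_0^{-1}f_t(\xi)-\xi)\big),\qquad \xi\in T_yS^n,
\]
and extend it by the identity. This is a smooth family of diffeomorphisms with $F_{0,y}=\op{id}$, and its construction is natural under $O(n+1)$. Near $y$ we have $F_{t,y}=f_t\circ f_0^{-1}$, so $F_{t,y}^*g_{th'}$ has the same $1$-jet at $y$ as $g_0$. The vector field $X_{h',y}=\partial_tF_{t,y}|_{t=0}$ is linear in $h'$, and continuous in $h'$ uniformly in $y$.

Now take $h'=h_j$. Let $\vartheta:[0,1]\to[0,1]$ be continuous, with $\vartheta=1$ on $[0,\frac12]$ and $\vartheta(1)=0$. Put
\[
 \Theta_{y,\rho}=F_{\vartheta(\rho)\ep_j,y}\circ\Phi_{y,\rho}.
\]
Let $\nu$ be the probability measure proportional to $|\psi|^p\mu$, where $\psi$ is the given solution for $g_{\ep_jh_j}$. The center of mass $c(y,\rho)=\int\Theta_{y,\rho}^{-1}(x)\,d\nu(x)$ is continuous in $(y,\rho)$, and it does not depend on $y$ when $\rho=1$. Since $\nu$ has bounded density, $c(y,\rho)\to-y$ uniformly as $\rho\to0$. The antipodal map is not null-homotopic in $\R^{n+1}\setminus0$, so $c$ vanishes at some point $(y_j,\rho_j)$.

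Define $a_j$ by $[\Theta_{y_j,\rho_j}^*g_{\ep_jh_j}]=[g_{a_j}]$. By conformal invariance $g_{a_j}$ admits a centered solution of energy $\leq1$. Property (b) holds by naturality.

We have $a_j=\Phi_j^*k_j$, where $[g_{k_j}]$ is the pullback of $[g_{\ep_jh_j}]$ by $F_{\vartheta(\rho_j)\ep_j,y_j}$. Taylor's formula in $\ep$ gives
\[
 k_j=\ep_j\big(h_j+\vartheta(\rho_j)\cL X_{h_j,y_j}\big)+\ep_j^2k_j',
\]
with $k_j'$ bounded in $C^2$. Hence $k_j=\ep_j(k_j^0+k_j^1)$, where $k_j^0=h+\vartheta(\rho_j)\cL X_{h,y_j}$ is bounded in $C^2$ and $k_j^1\to0$ in $C^2$. If $\rho_j\leq\frac12$, then the $1$-jets of $k_j$ and $k_j^0$ vanish at $y_j$, and so does that of $k_j^1$. By Lemma~\ref{lem:norms} property (a) holds with $\alpha_j=\Phi_j^*k_j^0$ and $\beta_j=\Phi_j^*k_j^1$.

The same lemma gives $\delta(a_j)=O(\ep_j)$ and $\|a_j\|_2^2=O(\ep_j^2\omega(\rho_j))$. Thus (c) follows from Proposition~\ref{prop:energy}.
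\end{proof}

\begin{corollary}\label{cor:open}
Let $n=3$ or $n\geq6$. Let $h\in\cA$, and suppose that there is $c>0$ such that
\begin{equation}\label{eq:criterion}
 Q_U(\Phi_{y,\rho}^*h)\geq c\,\tilde\omega(\rho)\qquad\text{for all $y$, $\rho$ and all unit vectors $U$}.
\end{equation}
Then there are a neighborhood $\cV$ of $h$ and $\ep_0>0$ such that, for $h'\in\cV$ and $0<\ep<\ep_0$, we have $\lm^+(S^n,[g_{\ep h'}])=\sigma_n$ and the infimum is not attained.
\end{corollary}
\begin{proof}
If not, then by Lemma~\ref{lem:reduction} there are sequences as in Proposition~\ref{prop:centering}. By~(\ref{eq:Q}) the quadratic form $Q_U$ is bounded on $W^{1,q}$ and depends only on the transverse traceless part. Using (a) and Lemma~\ref{lem:norms} we get
\[
 Q_{U_j}(a_j)\geq(c-o(1))\ep_j^2\tilde\omega(\rho_j).
\]
On the other hand, $R_{U_j}(a_j)=O(\ep_j^3\tilde\omega(\rho_j))$ by Lemma~\ref{lem:R}. As $\omega\leq\tilde\omega$, this contradicts (c).
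\end{proof}

\section{Equality on both sides of the spectrum}\label{sec:mirror}

In this section we construct the metrics announced in (i) and (ii). Consider the endomorphism of $\R^{n+1}$ given by
\[
 A=\op{diag}(-1,-1,0,\dots,0,1,1),
\]
with $n-3$ zeros. Let $\cW$ be the Weyl part of the Kulkarni-Nomizu square of $A$, and define $h$ on $S^n$ by
\begin{equation}\label{eq:h}
 \langle h(x)X,Y\rangle=\cW(X,x,Y,x).
\end{equation}
This tensor is invariant under $O(2)\times O(n-3)\times O(2)$. We let $W'$ denote the linearization at $g_0$ of the Weyl tensor. It is a second order differential operator on $\cA$ such that $W'\cL=0$.

\begin{lemma}\label{lem:h}
The tensor $h$ is nonzero, tracefree and divergence free. If $n\geq4$, then $W'h$ vanishes nowhere.
\end{lemma}
\begin{proof}
Consider a symmetric endomorphism with eigenvalues $t_1\leq\dots\leq t_m$, $m\geq4$. Its Kulkarni-Nomizu square has sectional curvatures proportional to $t_it_j$. If its Weyl part vanishes, then these have the form $c_i+c_j$, and this implies
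\begin{equation}\label{eq:cartan}
 (t_1-t_{m-1})(t_2-t_m)=0.
\end{equation}
This equality fails for $A$, so $\cW\neq0$ and $h\neq0$. Differentiating~(\ref{eq:h}) gives
\[
 \langle(\nabla_Zh)X,Y\rangle=\cW(X,Z,Y,x)+\cW(X,x,Y,Z).
\]
As $\cW$ is tracefree, we get $\op{tr}h=0$ and $\dv h=0$.

Differentiating again, we see that $\langle(\nabla^2_{V,Z}h)X,Y\rangle$ is $\cW(X,Z,Y,V)+\cW(X,V,Y,Z)$, up to terms containing a factor $g_0$. Such terms do not contribute to $W'h$. It follows that $W'h(x)$ is a nonzero universal multiple of the Weyl part of $\cW|_{T_xS^n}$. The latter is the Weyl part of the Kulkarni-Nomizu square of the compression of $A$ to $T_xS^n$. For $n\geq4$, by interlacing, the eigenvalues of this compression satisfy $t_1=-1$, $t_2\leq0\leq t_{n-1}$ and $t_n=1$. Hence~(\ref{eq:cartan}) fails again.
\end{proof}

\begin{lemma}\label{lem:lower}
There is $c>0$ such that $\|(\Phi_{y,\rho}^*h)^{\TT}\|_2^2\geq c\,\omega(\rho)$ for all $y$ and $\rho$.
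\end{lemma}
\begin{proof}
We use~(\ref{eq:TTnorm}) with $s=2$. For $n=3$ the right-hand side is at least $c\rho^3\|h+\cL X\|_2^2\geq c\rho^3\|h\|_2^2$.

Let $n\geq4$, and let $O$ be a ball of radius $t/10$ with $t\leq1$. Let $\chi\geq0$ be a cutoff function supported in $O$ and equal to $1$ on the concentric ball of half the radius, with $|\nabla^m\chi|\leq Ct^{-m}$ for $m\leq2$. By Lemma~\ref{lem:h},
\[
 ct^n\leq(W'h,\chi W'h)=(h+\cL X,(W')^*(\chi W'h))\leq Ct^{\frac n2-2}\|h+\cL X\|_{L^2(O)}.
\]
Thus $\int_O|h+\cL X|^2d\mu\geq ct^{n+4}$. For each $t=2^{-i}$ in $(\rho/2,1]$ choose such a ball centered at distance $t$ from $y$. These balls are disjoint, so the right-hand side of~(\ref{eq:TTnorm}) is at least $c\rho^n\sum_tt^{4-n}\geq c\,\omega(\rho)$.
\end{proof}

\begin{theorem}\label{thm:A}
Let $n\geq3$ and let $h$ be given by~(\ref{eq:h}). For all small enough $\ep>0$, every metric $\tilde g$ conformal to $g_{\ep h}$ and every eigenvalue $\lambda$ of $D_{\tilde g}$ satisfy
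\[
 |\lambda|\Vol(S^n,\tilde g)^{1/n}>\sigma_n.
\]
In particular, $g_{\ep h}$ is not conformally diffeomorphic to the round metric, we have $\lm^+=\lm^-=\sigma_n$, and neither infimum is attained.
\end{theorem}
\begin{proof}
For small $\ep$ the Dirac operator is invertible. By Lemma~\ref{lem:reduction} it is enough to show that, for either choice of $\Sigma$, there is no solution of energy $\leq1$ when $\ep$ is small. Suppose otherwise, and apply Proposition~\ref{prop:centering} with $h_j=h$.

In each summand of $\R^2\oplus\R^{n-3}\oplus\R^2$, the vectors orthogonal to $y_j$ form a subspace of codimension at most one. We can thus choose $n-2$ orthonormal vectors orthogonal to $y_j$, each lying in one of the summands. The corresponding reflections fix $y_j$ and $h$. By (b) the tensor $a_j$ is mirror symmetric.

By Corollary~\ref{cor:mirror}, property (a), and Lemmas~\ref{lem:norms} and~\ref{lem:lower}, we have
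\[
 Q_{U_j}(a_j)=\frac{\ep_j^2}4\big\|(\Phi_j^*h)^{\TT}+\beta_j^{\TT}\big\|_2^2\geq\Big(\frac c4-o(1)\Big)\ep_j^2\omega(\rho_j).
\]
By the second part of Lemma~\ref{lem:R} we have $|R_{U_j}(a_j)|\leq C\ep_j^3\omega(\rho_j)$. This contradicts (c).

Finally, the infimum is attained in the round class, so $g_{\ep h}$ cannot be conformally diffeomorphic to $g_0$.
\end{proof}

\begin{theorem}\label{thm:B}
For $n\geq6$ the conclusion of Theorem~\ref{thm:A} holds on an open set of conformal classes on $S^n$ whose closure contains the round class.
\end{theorem}
\begin{proof}
As in the previous proof, each $\Phi_{y,\rho}^*h$ is mirror symmetric. Corollary~\ref{cor:mirror} and Lemma~\ref{lem:lower} then give~(\ref{eq:criterion}) for either choice of $\Sigma$. We conclude by Corollary~\ref{cor:open}, since for $\cV$ open the set $\bigcup_{0<\ep<\ep_0}\ep\cV$ is open in $\cA$.
\end{proof}

\section{Spectral asymmetry in dimension three}\label{sec:three}

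In this section we assume that $n=3$. The product $e_1\cdot e_2\cdot e_3$ acts as $1$ on one of the two modules $\Sigma$ and as $-1$ on the other. By~(\ref{eq:T2}) we have
\[
 T_a^{(2)}=-\frac14\langle\curl a,a\rangle\,e_1\cdot e_2\cdot e_3,\qquad (\curl a)_{kl}=\sum_{i,j}\epsilon_{kij}\nabla_ia_{jl}.
\]
We may therefore label the modules $\Sigma_\pm$ in such a way that~(\ref{eq:Q}) becomes
\begin{equation}\label{eq:Q3}
 Q_U(a)=\frac14\big((1\pm\curl)a^{\TT},a^{\TT}\big),\qquad U\in\Sigma_\pm.
\end{equation}
The invariants $\lm^\pm$ below refer to the Dirac operator of $\Sigma_+$. Reversing the orientation exchanges them.

Let $\cT_+$ and $\cT_-$ be the positive and negative spectral subspaces of $\curl$ on smooth transverse traceless tensors. We orient $S^3=SU(2)$ so that the left-invariant elements of $\cA$ lie in $\cT_+$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:helicity}
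1) On $\cT_\pm$ we have $\pm\curl\geq3$, and $\pm(\curl a,a)$ is equivalent to $\|a\|_{H^{1/2}}^2$.

2) If $h\in\cT_+$, then $(\Phi_{y,\rho}^*h)^{\TT}\in\cT_+$ for all $y$ and $\rho$.
\end{lemma}

\begin{theorem}\label{thm:C}
Let $h$ be a nonzero element of $\cT_+$. There are a neighborhood $\cV$ of $h$ in $\cA$ and $\ep_0>0$ such that, for all $h'\in\cV$ and $0<\ep<\ep_0$,
\[
 \lm^-(S^3,[g_{\ep h'}])<\lm^+(S^3,[g_{\ep h'}])=\sigma_3,
\]
and the second infimum is not attained. In particular, this conclusion holds on an open set of conformal classes that contains all non-round left-invariant metrics sufficiently close to $g_0$.
\end{theorem}
\begin{proof}
Let $U\in\Sigma_+$ and $a=(\Phi_{y,\rho}^*h)^{\TT}$. By~(\ref{eq:Q3}), Lemma~\ref{lem:helicity} and the embedding $H^{1/2}\subset L^3$, we have $Q_U(a)\geq c\|a\|_3^2$. By~(\ref{eq:TTnorm}) with $s=3$,
\[
 \|a\|_3\geq c\rho\|h+\cL X\|_3\geq c\rho\|h\|_2.
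\]
Hence~(\ref{eq:criterion}) holds, and the claims about $\lm^+$ follow from Corollary~\ref{cor:open}.

Now let $U\in\Sigma_-$ and $a=\ep h'$. From $\frac32G_aU=U-G_aBU$ we get
\[
 \frac32(G_aU,U)=1-\frac23(K_aU,U).
\]
For the tensor $h$ itself $B_1U=0$. By Lemma~\ref{lem:R} and~(\ref{eq:B1B2}), as $h'\to h$ and $\ep\to0$ we therefore have
\[
 \ep^{-2}(K_aU,U)\longrightarrow\frac14((1-\curl)h,h)<0.
\]
Thus the supremum in~(\ref{eq:sharp}) exceeds its round value, that is, $\lm^-<\sigma_3$.

Every non-round left-invariant metric is homothetic to some $g_{\ep h}$ with $\ep>0$ and with $h$ left-invariant of norm $1$. These tensors $h$ form a compact set, which gives the last claim.
\end{proof}

\begin{remark}
Formula~(\ref{eq:Q3}) can be checked against the explicit spectrum of left-invariant metrics (see~\cite{Hit} for the Berger spheres). For $a=\op{diag}(a_1,a_2,a_3)$, the two eigenvalues nearest to $0$ have moduli $\frac12\sum e^{2a_i}$ and $\sum e^{-a_i}-\frac12\sum e^{2a_i}$. To second order these are $\frac32+|a|^2$ and $\frac32-\frac12|a|^2$, in agreement with the coefficients $\frac14(1\pm3)$.
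\end{remark}

\appendix
\section*{Appendix}

In this appendix we prove Lemma~\ref{lem:helicity}. The first part is the classical description of the tensor harmonics on $S^3$, and we include the argument for completeness.

We label the irreducible representations of $SU(2)\times SU(2)$ by pairs of spins $(l,j)$. In a left-invariant frame, vector fields and elements of $\cA$ are functions with values in the representations of spin $1$ and spin $2$ respectively. By the Peter-Weyl theorem, after complexification, the former decompose into the summands with $j\in\{|l-1|,\dots,l+1\}$, and the latter into those with $j\in\{|l-2|,\dots,l+2\}$. Each summand occurs once. The kernel of $\cL$ consists of the conformal Killing fields, i.e., of the summands with $l+j=1$. Hence the range of $\cL$ is made of the summands with $|j-l|\leq1$, and the transverse traceless tensors are made of those with $|j-l|=2$.

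Choose a left-invariant orthonormal frame with $\nabla_{X_i}X_j=\sum\epsilon_{ijk}X_k$. On components we have $\nabla_{X_i}=X_i+S_i$, where the $S_i$ generate the representation of spin $2$. On transverse traceless tensors $\curl=\frac12\sum S_i(X_i+S_i)$, up to the sign fixed by the orientation. The Casimir operators give $\sum S_i^2=-6$ and
\[
 \frac12\sum S_iX_i=-\frac12\big(j(j+1)-l(l+1)-6\big).
\]
The left-invariant tensors form the summand $(0,2)$. With our choice of orientation we thus have
\[
 \curl=\pm(j+l+1)\qquad\text{on the summands with $j-l=\pm2$}.
\]
Here $j+l+1\geq3$. The Casimir operator of $SU(2)\times SU(2)$ is elliptic of order two, and on these summands its eigenvalues are comparable to $(j+l+1)^2$. This proves 1).

For 2), let $Z_y$ be the gradient of $\langle x,y\rangle$ and let $\Phi_t$ be its flow, so that $\Phi_t=\Phi_{y,e^{-t}}$. Since $\Phi_t^*$ preserves the range of $\cL$, the tensor $a_t=(\Phi_t^*h)^{\TT}$ satisfies
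\[
 \dot a_t=(\op{Lie}_{Z_y}a_t)^{\TT}.
\]
The bilinear map $(y,a)\mapsto(\op{Lie}_{Z_y}a)^{\TT}$ is equivariant, and $\R^4$ is the representation $(\frac12,\frac12)$. Hence this map changes $j-l$ by at most $1$, and so it preserves both $\cT_+$ and $\cT_-$. It follows that the $\cT_-$ component $a_t^-$ of $a_t$ satisfies the same equation. An integration by parts gives
\[
 \frac d{dt}\|a_t^-\|_2^2=2(\op{Lie}_{Z_y}a_t^-,a_t^-)\leq C\|a_t^-\|_2^2.
\]
Since $a_0^-=0$, we conclude that $a_t^-=0$ for all $t\geq0$. \qed

\end{document}
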